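\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sq}{\sqrt{-\Delta_D}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Dispersion outside an arbitrary convex obstacle]{Dispersive estimates for the wave equation outside an arbitrary convex obstacle in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet wave flow outside any closed convex subset of $\R^3$ satisfies the dispersive and Strichartz estimates of the free flow, at all times and frequencies, with constants independent of the obstacle. No smoothness, curvature or boundedness is assumed. The same holds in $\R^2$, and in every dimension outside convex cylinders whose cross-section has dimension at most three. The proof rests on a maximum principle for integrals of the wave along rays. We also show that the corresponding dispersive estimate for the Schr\"odinger flow fails outside some smooth convex body in $\R^3$.
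\end{abstract}

\maketitle

\section{General setting}

Let $\Theta\subsetneq\R^d$, $d\geq2$, be a nonempty closed convex set and let $\Omega=\R^d\setminus\Theta$. The Dirichlet Laplacian $\Delta_D$ is defined by the form $\int|\nabla u|^2$ on $H^1_0(\Omega)$. We study the equation
\begin{equation}\label{WE}
(\partial_t^2-\Delta_D)u=0\ \text{ in }\Omega,\qquad u|_{t=0}=u_0,\quad \partial_tu|_{t=0}=u_1 .
\end{equation}
When there is no obstacle, solutions obey the Strichartz estimates \cite{St,GV,KT}
\begin{equation}\label{SE}
\|u\|_{L^q(\R;L^r)}\leq C\big(\|u_0\|_{\dot H^\beta}+\|u_1\|_{\dot H^{\beta-1}}\big)
\end{equation}
for the exponents
\begin{equation}\label{adm}
2\leq q\leq\infty,\quad 2\leq r<\infty,\quad \frac2q+\frac{d-1}r\leq\frac{d-1}2,\quad \beta=\frac d2-\frac dr-\frac1q .
\end{equation}
They are consequences of the dispersive estimate
\begin{equation}\label{dispfree}
\|\chi(h\sqrt{-\Delta})e^{\pm it\sqrt{-\Delta}}\|_{L^1(\R^d)\to L^\infty(\R^d)}\leq Ch^{-d}\min\{1,(h/|t|)^{\frac{d-1}2}\},\qquad \chi\in C_0^\infty(0,\infty).
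\end{equation}

Outside a smooth compact obstacle of positive curvature, H.~Smith and C.~Sogge \cite{SS95} obtained local Strichartz estimates without proving dispersion, and these were made global in time in \cite{SS00,Bu,Me}. For general smooth boundaries, \cite{BSS} gives a smaller range of exponents. Dispersion itself is sensitive to the geometry: it fails inside strictly convex domains \cite{ILLP}.

Much less is known about dispersion outside convex sets. O.~Ivanovici and G.~Lebeau \cite{IL} announced it, for both the wave and the Schr\"odinger flows, outside smooth, compact, strictly convex obstacles in $\R^3$. The proof for the ball is in \cite{Iv}, where the general case is postponed. The same papers show that \eqref{dispfree} fails outside a ball when $d\geq4$, because of the Poisson--Arago spot. F.~Iandoli and O.~Ivanovici \cite{II} proved dispersion for waves outside the circular cylinder in $\R^3$, as a first model of a boundary with a vanishing curvature. The proofs in \cite{Iv,II} combine the Melrose--Taylor parametrix with separation of variables.

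Our purpose is to treat all convex obstacles of $\R^3$ at once. These include cylinders with arbitrary convex cross-section, bodies with flat points, polyhedra, cones and flat screens. In this generality we do not try to describe the diffracted wave. We show instead that a weighted time integral of the fundamental solution lies between zero and its free counterpart.

We write $A\lesssim B$ for $A\leq CB$, where $C$ does not depend on $\Theta$, $h$ or $t$. Our only hypothesis, besides convexity, is
\begin{equation}\tag{H}
d\in\{2,3\},\qquad\text{or}\qquad d\geq4\ \text{ and }\ \Theta=\Theta'\times\R^{d-3}\ \text{ with }\Theta'\subset\R^3 .
\end{equation}

\begin{thm}\label{thmdisp}
Let $\Theta$ be a closed convex set satisfying {\rm(H)}, and let $\chi\in C_0^\infty(0,\infty)$. For all $h>0$ and $t\in\R$,
\begin{equation}\label{disp}
\|\chi(h\sq)e^{\pm it\sq}\|_{L^1(\Omega)\to L^\infty(\Omega)}\leq C(d,\chi)\,h^{-d}\min\{1,(h/|t|)^{\frac{d-1}2}\}.
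\end{equation}
For $\chi_0\in C_0^\infty(\R)$ we also have
\[
\|\chi_0(\sq)e^{\pm it\sq}\|_{L^1(\Omega)\to L^\infty(\Omega)}\leq C(d,\chi_0)(1+|t|)^{-\frac{d-1}2}.
\]
The constants do not depend on $\Theta$.
\end{thm}

\begin{thm}\label{thmStri}
Under the same assumptions, the solutions of \eqref{WE} satisfy \eqref{SE} for all exponents \eqref{adm}, with $\|f\|_{\dot H^\beta}=\|(-\Delta_D)^{\beta/2}f\|_{L^2(\Omega)}$ and $C=C(d,q,r)$.
\end{thm}

Theorem \ref{thmdisp} contains the main theorem of \cite{II}, the wave estimate for the ball in \cite{Iv}, and the wave estimate announced in \cite{IL}. The number three in (H) cannot be increased, since \eqref{disp} fails outside $B_{d_1}(0,1)\times\R^{d-d_1}$ whenever $d_1\geq4$ \cite{Iv}.

Both theorems follow from a comparison with the free flow, in which the constant is $1$. For a function $k$ on $[0,\infty)$ with $k(|\cdot|)\in L^1(\R^d)$, set
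\[
\widehat k(|\xi|)=\int_{\R^d}e^{-ix\cdot\xi}k(|x|)\,dx,\qquad k*f(x)=\int_\Omega k(|x-y|)f(y)\,dy .
\]

\begin{thm}\label{thmcomp}
Let $\Theta$ be a closed convex set satisfying {\rm(H)}. If $k$ is nonnegative and nonincreasing, and $k(|\cdot|)\in L^1(\R^d)$, then
\begin{equation}\label{comp}
0\leq\widehat k(\sq)f\leq k*f\qquad\text{for all }0\leq f\in L^2(\Omega).
\end{equation}
If $k(|\cdot|)$ is any complex-valued Schwartz function, then
\begin{equation}\label{var}
|\widehat k(\sq)f|\leq k^\#*|f|\quad\text{for all }f\in L^2(\Omega),\qquad\text{where } k^\#(r)=\int_r^\infty|k'(s)|\,ds .
\end{equation}
\end{thm}

When $k$ is a Gaussian, \eqref{comp} is the usual domination of the Dirichlet heat kernel, which holds in any open set. Convexity allows us to take $k=1_{[0,T]}$. For $d=3$, if $E$ denotes the kernel of $\sin(t\sq)/\sq$, this choice reads
\[
0\leq4\pi\int_0^Tt\,E(t,x,y)\,dt\leq1_{|x-y|\leq T}.
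\]

Since \cite{IL,Iv} treat the wave and Schr\"odinger flows together, it is natural to ask whether Theorem \ref{thmdisp} has a Schr\"odinger analogue. The answer is negative, even if the constant may depend on the obstacle.

\begin{thm}\label{thmSch}
There is a compact convex set $\Theta\subset\R^3$ with $C^\infty$ boundary such that
\[
\limsup_{t\to0^+}\ t^{3/2}\|e^{it\Delta_D}\|_{L^1(\Omega)\to L^\infty(\Omega)}=\infty .
\]
\end{thm}

This obstacle has a flat point. Theorem \ref{thmSch} therefore does not decide the Schr\"odinger estimate announced in \cite{IL} for positively curved obstacles.

\subsection{The incoming wave}\label{secinc}
We call $\Theta\subset\R^3$ \emph{regular} if it is a compact convex body with smooth boundary and positive definite second fundamental form. The latter means that $d\nu(\xi)\cdot\xi>0$ for every tangent vector $\xi\neq0$, where $\nu$ is the unit normal pointing into $\Omega$. The core of the paper is the following maximum principle, in which time runs backwards.

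\begin{prop}\label{propmax}
Let $\Theta$ be regular. Let $u\in C^\infty([0,\infty)\times\overline\Omega)$ be real-valued and vanish for $t\geq T$. For $t>0$ put
\begin{equation}\label{ZF}
Z=\frac ut,\qquad F=\frac{(\partial_t^2-\Delta)u}t=\Big(\partial_t^2+\frac2t\partial_t-\Delta\Big)Z .
\end{equation}
Assume that
\begin{equation}\label{mono}
\partial_tF\leq0\ \text{ in }(0,\infty)\times\Omega,\qquad \partial_tZ\leq0\ \text{ on }(0,\infty)\times\partial\Omega .
\end{equation}
Then $u(0,\cdot)\geq0$ in $\Omega$.
\end{prop}

Let us check that this gives \eqref{comp} when $\Theta$ is regular, $k\in C_0^\infty([0,\infty))$ is nonincreasing, and $0\leq f\in C_0^\infty(\Omega)$. The function
\begin{equation}\label{defu}
u(t)=\int_t^\infty\frac{\sin((s-t)\sq)}{\sq}f\ s\,k(s)\,ds
\end{equation}
is smooth up to the boundary, because $f$ lies in the domain of every power of $\Delta_D$. It vanishes on $\partial\Omega$ and for large $t$, and its source term is $F=k(t)f(x)$. Thus \eqref{mono} holds. In dimension three, $\widehat k(\lambda)=4\pi\int_0^\infty\lambda^{-1}\sin(s\lambda)\,s\,k(s)\,ds$, so that
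\[
\widehat k(\sq)f=4\pi u(0)\geq0 .
\]

Define the incoming wave $u_{free}$ by \eqref{defu}, with the Laplacian of $\R^3$ in place of $\Delta_D$. Kirchhoff's formula gives
\[
\frac{u_{free}(t,x)}t=\frac1{4\pi}\int_{\R^3}\Big(\frac1t+\frac1{|y|}\Big)k(t+|y|)f(x-y)\,dy,
\]
which is nonincreasing in $t$. The difference $u_{free}-u$ has no source and equals $u_{free}$ on $\partial\Omega$, so it also satisfies \eqref{mono}. Hence $4\pi u(0)\leq4\pi u_{free}(0)=k*f$, which is the upper bound in \eqref{comp}.

\begin{rmq}
Several ingredients have classical precedents. Proposition \ref{propK} is a formula of Kirchhoff--Sobolev type, and \eqref{curv} is the law of geometrical optics for the curvature of a reflected front. Reductions of the wave equation to an elliptic equation in angular variables are familiar in wedge diffraction, from Keller and Blank \cite{KB} and from Malyuzhinets' transform along rays \cite{Ma}. Section \ref{secsign} uses a reduction of this kind at every boundary point, and couples the resulting equations by moving the point along the boundary. For maximum properties of the Cauchy problem without boundary, see \cite{Sa}.
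\end{rmq}

In Section \ref{secpar} we express $u(0,x_0)$ through a direct wave, a reflected wave and a remainder. In Section \ref{secsign} we show that the remainder has a sign, which proves Proposition \ref{propmax}. Section \ref{secdisp} passes to arbitrary convex sets and proves Theorems \ref{thmdisp}--\ref{thmcomp}. Theorem \ref{thmSch} is proved in Section \ref{secSch}, using an oscillatory integral computed in the Appendix.

\section{Parametrix for \eqref{WE} when the obstacle is regular}\label{secpar}

In this section and the next, $\Theta\subset\R^3$ is regular and $u,Z,F$ are as in Proposition \ref{propmax}.

\subsection{The reflected phase}
Fix $x_0\in\Omega$. The direct and reflected phases are
\[
\phi_0(x)=|x-x_0|,\qquad \phi_R(x)=\min_{p\in\Theta}\big(|x_0-p|+|p-x|\big)\geq\phi_0(x).
\]
For $p\in\partial\Omega$ let
\[
\ell=|p-x_0|,\qquad \mu=\frac{(x_0-p)\cdot\nu(p)}\ell,\qquad \omega_p=\frac{p-x_0}\ell+2\mu\,\nu(p).
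\]
The unit vector $\omega_p$ is the reflected direction, and $\omega_p\cdot\nu(p)=\mu$. The illuminated parts of the boundary and of the domain are
\[
\Gamma=\{p\in\partial\Omega:\mu>0\},\qquad \Omega_+=\{x:[x_0,x]\cap\Theta=\emptyset\}.
\]
The apparent contour $\{\mu=0\}$ has surface measure zero. Indeed, the differential of $\ell\mu$ is $\xi\mapsto(x_0-p)\cdot d\nu(\xi)$, and this is nonzero when $x_0-p$ is tangent to $\partial\Omega$.

\begin{lemma}\label{lemgeo}
\begin{enumerate}
\item The function $\phi_R$ is convex on $\R^3$. In $\Omega$ it is locally $C^{1,1}$ and $|\nabla\phi_R|=1$. On $\Omega\setminus\Omega_+$ we have $\phi_R=\phi_0$ and $\nabla\phi_R=\nabla\phi_0$.
\item The map $(p,r)\mapsto p+r\omega_p$ is a diffeomorphism from $\Gamma\times(0,\infty)$ onto $\Omega_+$. In these coordinates $\phi_R=\ell+r$, $\nabla\phi_R=\omega_p$, and
\begin{equation}\label{jac}
\Big(\Delta\phi_R-\frac2{\phi_R}\Big)dx=\mu\Big(\kappa_1+\kappa_2+2\kappa_1\kappa_2\frac{\ell r}{\ell+r}\Big)dr\,d\sigma(p),
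\end{equation}
where $\kappa_1,\kappa_2\geq0$ depend only on $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We minimize a jointly convex function of $(p,x)$ over a convex set of $p$, so $\phi_R$ is convex. Locally in $\Omega$ it is a minimum of functions with uniformly bounded Hessians, so it is also semiconcave, hence $C^{1,1}$. Its gradient is $(x-p)/|x-p|$ for any minimizer $p$. On $\Omega\setminus\Omega_+$ the nonnegative function $\phi_R-\phi_0$ vanishes, and therefore so does its gradient.

(2) Let $p\in\Gamma$. The mirror image of $x_0$ in the tangent plane at $p$ is $x_0^*=p-\ell\omega_p$. For $p'\in\Theta\setminus\{p\}$ we have $|x_0-p'|>|x_0^*-p'|$. If $x=p+r\omega_p$ with $r\geq0$, it follows that
\[
|x_0-p'|+|p'-x|>|x-x_0^*|=\ell+r .
\]
Thus $p$ is the unique minimizer for $x$. This gives injectivity and the values of $\phi_R$ and $\nabla\phi_R$. For $r>0$, both $x$ and $x_0$ lie strictly on the outer side of the tangent plane, so $x\in\Omega_+$.

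Conversely, let $x\in\Omega_+$ and let $p$ be a minimizer. Since $p\notin[x_0,x]$, the vector $\frac{x_0-p}{|x_0-p|}+\frac{x-p}{|x-p|}$ is nonzero. By minimality, $p\in\partial\Omega$ and this vector equals $\lambda\nu(p)$ with $\lambda>0$. Both summands have length one, which forces $\lambda=2\mu$. Hence $p\in\Gamma$ and $x=p+r\omega_p$ for some $r>0$.

It remains to compute the Jacobian. The orthogonal projection $\Pi:T_p\partial\Omega\to\omega_p^\perp$ multiplies areas by $\mu$. Write the differential of $p\mapsto\omega_p$ as $H\Pi$, where $H$ acts on $\omega_p^\perp$. The vectors $\omega_p$ and $(p-x_0)/\ell$ have the same tangential part. Differentiating the definition of $\omega_p$, we therefore find, for $\xi,\xi'\in T_p\partial\Omega$,
\begin{equation}\label{curv}
H\Pi\xi\cdot\Pi\xi'=\frac1\ell\,\Pi\xi\cdot\Pi\xi'+2\mu\,d\nu(\xi)\cdot\xi' .
\end{equation}
So $H$ is symmetric, with eigenvalues $h_i=\ell^{-1}+\kappa_i$ and $\kappa_i\geq0$. The Jacobian of $(p,r)\mapsto p+r\omega_p$ is $J=\mu(1+rh_1)(1+rh_2)>0$, and $\Delta\phi_R=\partial_r\log J$. Consequently
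\[
\Delta\phi_R-\frac2{\phi_R}=\sum_{i=1}^2\Big(\frac{h_i}{1+rh_i}-\frac1{\ell+r}\Big)=\sum_{i=1}^2\frac{\ell\kappa_i}{(\ell+r)(1+rh_i)} .
\]
Multiplying by $J$ and using $1+rh_i=\frac{\ell+r}\ell+r\kappa_i$ gives \eqref{jac}.
\end{proof}

\subsection{The representation formula}
We use the parametrix $\big(\delta(t-\phi_0)-\delta(t-\phi_R)\big)/(4\pi t)$. Its reflected amplitude does not solve the transport equation, and the error is the last term of the following identity.

\begin{prop}\label{propK}
We have
\begin{equation}\label{Kir}
\begin{aligned}
4\pi u(0,x_0)={}&\int_{\Omega_+}\big(F(\phi_0(x),x)-F(\phi_R(x),x)\big)\,dx-2\int_\Gamma\mu\,\partial_tZ(\ell,p)\,d\sigma(p)\\
&-\int_{\Omega_+}\Big(\Delta\phi_R-\frac2{\phi_R}\Big)\partial_tZ(\phi_R(x),x)\,dx ,
\end{aligned}
\end{equation}
and the integrals converge absolutely.
\end{prop}

\begin{proof}
For a positive $C^{1,1}$ function $\phi$ with $|\nabla\phi|=1$, set
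\[
X_\phi(x)=(\nabla_xZ)(\phi(x),x)-(\partial_tZ)(\phi(x),x)\nabla\phi(x).
\]
The mixed derivatives of $Z$ cancel in the divergence, and \eqref{ZF} gives
\[
\dv X_\phi=-F(\phi,x)-\Big(\Delta\phi-\frac2\phi\Big)\partial_tZ(\phi,x).
\]
Let $X=X_{\phi_0}-X_{\phi_R}$. This field is locally Lipschitz in $\Omega\setminus\{x_0\}$, bounded near $\partial\Omega$, and zero for $|x-x_0|\geq T$. By Lemma \ref{lemgeo} it vanishes on $\Omega\setminus\Omega_+$, so its divergence vanishes almost everywhere there. Since $\Delta\phi_0=2/\phi_0$, in $\Omega_+\setminus\{x_0\}$ we have
\[
\dv X=-F(\phi_0,x)+F(\phi_R,x)+\Big(\Delta\phi_R-\frac2{\phi_R}\Big)\partial_tZ(\phi_R,x).
\]
Each term is integrable. Indeed $F=O(1/t)$, $\phi_R\geq\dist(x_0,\Theta)$, and the Laplacian of a convex function on $\R^3$ is a locally finite positive measure.

Apply the divergence theorem in $\{\dist(x,\Theta)>\varepsilon,\ |x-x_0|>\varepsilon\}$ and let $\varepsilon\to0$. On the small sphere, $X=u(0,x_0)\varepsilon^{-2}\nabla\phi_0+O(\varepsilon^{-1})$. Its contribution to the outward flux tends to $-4\pi u(0,x_0)$.

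The other boundary component consists of the points $p+\varepsilon\nu(p)$, with outward normal $-\nu(p)$. If $\mu<0$, the segment $[x_0,p]$ meets the interior of $\Theta$, and $X(p+\varepsilon\nu)=0$ for small $\varepsilon$. If $\mu>0$, then $p+\varepsilon\nu\in\Omega_+$, and its minimizer tends to $p$, which is the unique minimizer for $x=p$. Hence $\nabla\phi_R(p+\varepsilon\nu)\to\omega_p$ and $X(p+\varepsilon\nu)\to2\mu\,\partial_tZ(\ell,p)\nu$. By dominated convergence,
\[
\int_{\Omega_+}\dv X\,dx=-4\pi u(0,x_0)-2\int_\Gamma\mu\,\partial_tZ(\ell,p)\,d\sigma(p),
\]
which is \eqref{Kir}.
\end{proof}

\section{Sign of the remainder when the obstacle is regular}\label{secsign}

The first two terms on the right of \eqref{Kir} are nonnegative by \eqref{mono}. We have no sign for $\partial_tZ$ inside $\Omega$. By \eqref{jac}, however, we only need the signs of two of its integrals along each reflected ray.

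\subsection{Integrals along outgoing rays}
Extend $Z$ smoothly to $(0,\infty)\times\R^3$, keeping $Z=0$ for $t\geq T$, and extend $F$ by \eqref{ZF}. For $p\in\R^3$, $\omega\in\mathbb S^2$, $\rho>0$ and $c\geq1$, define
\begin{equation}\label{defW}
W(p,\omega,\rho,c)=\int_0^\infty Z(\tau,p+r\omega)\,dr,\qquad \tau=\sqrt{\rho^2+2c\rho r+r^2}.
\end{equation}
Only $r\leq T$ contributes, and $W$ is smooth up to $c=1$. We record that
\begin{equation}\label{dtau}
\partial_r\tau=\frac{c\rho+r}\tau,\qquad \partial_\rho\tau=\frac{\rho+cr}\tau>0,\qquad \partial_c\tau=\frac{\rho r}\tau\geq0 .
\end{equation}
Introduce the operators
\[
\LL=\Delta_\omega+\partial_c\big((c^2-1)\partial_c\big),\qquad Y=\omega\cdot\nabla_p+c\,\partial_\rho-\frac{c^2-1}\rho\,\partial_c ,
\]
where $\Delta_\omega$ is the Laplacian of $\mathbb S^2$.

\begin{lemma}\label{lemW}
We have
\begin{equation}\label{eqW}
\LL W=-\int_0^\infty r^2F(\tau,p+r\omega)\,dr,\qquad YW=-Z(\rho,p).
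\end{equation}
\end{lemma}

\begin{proof}
From \eqref{dtau} we obtain
\[
r^2(\partial_r\tau)^2-(c^2-1)(\partial_c\tau)^2=r^2,\qquad \partial_r(r^2\partial_r\tau)-\partial_c\big((c^2-1)\partial_c\tau\big)=\frac{2r^2}\tau .
\]
Put $z=Z(\tau,p+r'\omega)$, where $\tau$ depends on $r$ and $r'$ is an independent variable. These identities and the expression of the Laplacian in polar coordinates give
\begin{align*}
\partial_r(r^2\partial_rz)-\partial_c\big((c^2-1)\partial_cz\big)&=r^2\Big(\partial_t^2Z+\frac2\tau\partial_tZ\Big),\\
\partial_{r'}(r'^2\partial_{r'}z)+\Delta_\omega z&=r'^2\Delta Z .
\end{align*}
Subtract the second line from the first and set $r'=r$. The result is
\[
\frac d{dr}\Big[r^2(\partial_rz-\partial_{r'}z)\big|_{r'=r}\Big]-\LL z\big|_{r'=r}=r^2F(\tau,p+r\omega),
\]
because the terms $\partial_r\partial_{r'}z$ cancel in the total derivative. The bracket vanishes at $r=0$ and for $r\geq T$. Integration in $r$ proves the first formula.

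For the second, \eqref{dtau} gives $Y\tau=\partial_r\tau$. Hence $Y[Z(\tau,p+r\omega)]=\frac d{dr}Z(\tau,p+r\omega)$, and we integrate again.
\end{proof}

\subsection{Monotonicity}
Let
\[
\Sigma=\{(p,\omega)\in\partial\Omega\times\mathbb S^2:\ \omega\cdot\nu(p)\geq0\}.
\]
For $(p,\omega)\in\Sigma$, convexity ensures that the ray in \eqref{defW} stays in $\overline\Omega$.

\begin{prop}\label{propW}
On $\Sigma\times(0,\infty)\times[1,\infty)$ we have $\partial_\rho W\leq0$ and $\partial_cW\leq0$.
\end{prop}

\begin{proof}
Fix $\rho_0>0$ and let $D=\Sigma\times[\rho_0,\infty)\times[1,\infty)$. We compare $W$ with the barrier $B=(\rho c)^{-1/2}$. Since $Y(\rho c)=1$, we have
\begin{equation}\label{eqB}
YB=-\tfrac12(\rho c)^{-3/2},\qquad \LL B=-\tfrac14\rho^{-1/2}\big(c^{-1/2}+3c^{-5/2}\big).
\end{equation}
Set
\[
\delta=\sup_D\ \max\Big(\frac{\partial_\rho W}{|\partial_\rho B|},\frac{\partial_cW}{|\partial_cB|}\Big),
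\]
and suppose, for a contradiction, that $\delta>0$.

On the support of the integrand in \eqref{defW}, we have $\rho_0\leq\rho\leq\tau\leq T$ and $cr\leq T^2/(2\rho_0)$. By \eqref{dtau}, $\partial_\rho W=O(c^{-1})$ and $\partial_cW=O(c^{-2})$ uniformly on $D$. The two quotients thus vanish for $\rho\geq T$ and are $O(c^{-1/2})$. As $\Sigma$ is compact, $\delta$ is finite and is attained at some point $m=(p,\omega,\rho,c)\in D$.

Let $V=W+\delta B$, and denote its derivatives by subscripts. Then $V_\rho\leq0$ and $V_c\leq0$ on $D$. One of these two functions, which we call $U$, vanishes at $m$, and so attains its maximum over $D$ there.

By \eqref{eqW}, \eqref{dtau} and \eqref{mono}, the functions $\LL W$ and $YW$ are nondecreasing in $\rho$ and in $c$ on $D$. Both functions in \eqref{eqB} have strictly positive derivatives in $\rho$ and in $c$. Hence, on $D$,
\begin{align}
0&<\partial_\rho(YV)=YV_\rho+\frac{c^2-1}{\rho^2}V_c, &
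0&<\partial_c(YV)=YV_c+V_\rho-\frac{2c}\rho V_c,\label{ineqY}\\
0&<\partial_\rho(\LL V)=\LL V_\rho, &
0&<\partial_c(\LL V)=\LL V_c+2c\,\partial_cV_c+2V_c .\label{ineqL}
\end{align}

\smallskip
\noindent\textbf{The glancing case: $\omega\cdot\nu(p)=0$.}
Choose a curve $p(s)$ in $\partial\Omega$ with $p(0)=p$ and $p'(0)=\omega$. Then
\[
\frac d{ds}\,\omega\cdot\nu(p(s))\Big|_{s=0}=d\nu(\omega)\cdot\omega>0,
\]
so $(p(s),\omega)\in\Sigma$ for small $s\geq0$. Put
\[
\rho(s)=\sqrt{\rho^2+2c\rho s+s^2}\geq\rho,\qquad c(s)=\frac{c\rho+s}{\rho(s)}\geq1 .
\]
The curve $(p(s),\omega,\rho(s),c(s))$ starts at $m$ with velocity $Y$ and stays in $D$ for small $s\geq0$. Therefore $YU(m)\leq0$. If $U=V_\rho$, this contradicts the first inequality in \eqref{ineqY}, because $V_c\leq0$. If $U=V_c$, it contradicts the second, because $V_\rho\leq0$ and $V_c(m)=0$.

\smallskip
\noindent\textbf{The non-glancing case: $\omega\cdot\nu(p)>0$.}
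Here $\omega$ may vary in a full neighborhood in $\mathbb S^2$, so $\Delta_\omega U(m)\leq0$. If $c>1$, then $\partial_cU=0$ and $\partial_c^2U\leq0$ at $m$. If $c=1$, then $\partial_cU\leq0$ at $m$, and the coefficient $c^2-1$ of $\partial_c^2$ vanishes. In both situations
\[
\LL U(m)\leq0,\qquad \partial_cU(m)\leq0,\qquad U(m)=0 .
\]
This contradicts the inequality in \eqref{ineqL} that corresponds to $U$.

\smallskip
We conclude that $\delta\leq0$. Since $\rho_0$ was arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propmax}]
At $\rho=\ell$ and $c=1$ we have $\tau=\ell+r$, $\partial_\rho\tau=1$ and $\partial_c\tau=\ell r/(\ell+r)$. By \eqref{jac}, the last term of \eqref{Kir}, with its sign, is therefore
\[
-\int_\Gamma\mu\,\Big[(\kappa_1+\kappa_2)\,\partial_\rho W+2\kappa_1\kappa_2\,\partial_cW\Big](p,\omega_p,\ell,1)\,d\sigma(p).
\]
As $(p,\omega_p)\in\Sigma$, this is nonnegative by Proposition \ref{propW}. The other two terms are nonnegative by \eqref{mono} and $\phi_0\leq\phi_R$. Hence $u(0,x_0)\geq0$.
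\end{proof}

\section{Dispersive estimates when the obstacle is an arbitrary convex set}\label{secdisp}

\subsection{Proof of Theorem \ref{thmcomp}}
Both $\widehat k(\sq)f$ and $k*f$ depend continuously, in $L^2$, on $f\in L^2$ and on $k(|\cdot|)\in L^1$. It is thus enough to prove \eqref{comp} for $0\leq f\in C_0^\infty(\Omega)$ and nonincreasing $k\in C_0^\infty([0,\infty))$. For regular obstacles this was done in Section \ref{secinc}.

\smallskip
\noindent\textbf{Compact obstacles in $\R^3$.}
There are regular obstacles $\Theta_j$ with $\Theta\subset\Theta_j\subset\{\dist(\cdot,\Theta)\leq1/j\}$. To obtain one, mollify the convex function $\dist(\cdot,\Theta)$ at scale $\varepsilon$, add $\varepsilon|x|^2$, and take the sublevel set at height $1/(2j)$, with $\varepsilon$ small enough.

Let $\Omega_j=\R^3\setminus\Theta_j$ and $R=(1-\Delta_D)^{-1}$. Let $R_j$ be the corresponding resolvent of $\Omega_j$, extended by zero to $L^2(\Omega)$. Then $R_jg$ is the $H^1$-orthogonal projection of $Rg$ onto $H_0^1(\Omega_j)$. Every function of $C_0^\infty(\Omega)$ belongs to $H_0^1(\Omega_j)$ for large $j$, so $R_j\to R$ strongly. By polynomial approximation, $\varphi(R_j)\to\varphi(R)$ strongly for every $\varphi\in C([0,1])$. Taking $\varphi(s)=\widehat k(\sqrt{s^{-1}-1})$, with $\varphi(0)=0$, we pass to the limit in \eqref{comp}.

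\smallskip
\noindent\textbf{Unbounded obstacles in $\R^3$.}
If $k$ is supported in $[0,T]$, then \eqref{defu} expresses $\widehat k(\sq)f$ through the wave flow up to time $T$. By finite speed of propagation, it is unchanged when $\Theta$ is replaced by its intersection with a sufficiently large closed ball.

\smallskip
\noindent\textbf{Other dimensions.}
Let $\Omega=\Omega'\times\R^n$, and let $\Delta_D'$ be the Dirichlet Laplacian of $\Omega'$. For $z\in\R^n$, the function $k_z(r)=k(\sqrt{r^2+|z|^2})$ is nonincreasing in $r$. Taking $\widehat{k_z}$ in the dimension of $\Omega'$, we have
\[
\widehat k\big(\sqrt{\lambda^2+|\zeta|^2}\big)=\int_{\R^n}e^{-iz\cdot\zeta}\,\widehat{k_z}(\lambda)\,dz .
\]
A Fourier transform in the last $n$ variables then gives
\begin{equation}\label{prod}
\big(\widehat k(\sq)f\big)(\cdot,z)=\int_{\R^n}\widehat{k_{z'}}\big(\sqrt{-\Delta_D'}\big)f(\cdot,z-z')\,dz' .
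\end{equation}
Thus \eqref{comp} for $\Omega'$ implies \eqref{comp} for $\Omega$, which settles the case $d\geq4$.

The converse implication also holds. Apply \eqref{comp} on $\Omega$ to $f_1\otimes g$ and test against $f_2\otimes g$, where $f_1,f_2,g\geq0$. Let $g$ run through an approximate identity. The map $z\mapsto k_z(|\cdot|)$ is continuous into $L^1$ and $k_0=k$, so \eqref{prod} yields \eqref{comp} for $\Omega'$. With $n=1$ this settles the case $d=2$.

\smallskip
\noindent\textbf{General kernels.}
Let $M_T$ be the operator $\widehat k(\sq)$ for $k=1_{[0,T]}$. By \eqref{comp}, $|M_Tf|\leq M_T|f|\leq1_{[0,T]}*|f|$. If $k(|\cdot|)$ is a Schwartz function, then $k=-\int_0^\infty k'(T)1_{[0,T]}\,dT$, with convergence in $L^1(\R^d)$. Therefore
\[
|\widehat k(\sq)f|\leq\int_0^\infty|k'(T)|\,|M_Tf|\,dT\leq k^\#*|f| ,
\]
which is \eqref{var}.\qed

\subsection{Dispersive bounds at frequency $1/h$}
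The class of obstacles is invariant under dilations, so it suffices to prove \eqref{disp} for $h=1$. Let $k(|\cdot|)$ be the Schwartz function with $\widehat k(\lambda)=\chi(\lambda)e^{\pm it\lambda}$, that is, the kernel of the free flow.

The Fourier transform of the surface measure of $\mathbb S^{d-1}$ has the form $\sum_\pm e^{\pm i|x|}a_\pm(|x|)$, where $a_\pm$ are symbols of order $-\frac{d-1}2$. Using polar coordinates and integrating by parts in $\lambda$, we get for every $N$
\[
|k'(r)|\leq C_N(1+r)^{-\frac{d-1}2}\big(1+\big|r-|t|\big|\big)^{-N}.
\]
By \eqref{var},
\[
\|\chi(\sq)e^{\pm it\sq}\|_{L^1\to L^\infty}\leq\int_0^\infty|k'(r)|\,dr\lesssim(1+|t|)^{-\frac{d-1}2}.
\]
This proves \eqref{disp}, uniformly for $\chi$ in bounded subsets of $C_0^\infty(0,\infty)$.

\subsection{Small frequency case}
For $\lambda>0$ write $\chi_0(\lambda)=\sum_{j\geq j_0}\psi_j(2^j\lambda)$, where $(\psi_j)$ is bounded in $C_0^\infty(0,\infty)$. Zero is not an eigenvalue of $\Delta_D$, so we may sum \eqref{disp} over $h=2^j$:
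\[
\|\chi_0(\sq)e^{\pm it\sq}\|_{L^1\to L^\infty}\lesssim\sum_{j\geq j_0}2^{-jd}\min\{1,(2^j/|t|)^{\frac{d-1}2}\}\lesssim(1+|t|)^{-\frac{d-1}2}.
\]
This completes the proof of Theorem \ref{thmdisp}.\qed

\subsection{Strichartz estimates}
We use two known results. The first is \cite[Theorem 1.2]{KT}. If $U(t)$ is uniformly bounded on $L^2$ and $\|U(t)U(s)^*\|_{L^1\to L^\infty}\lesssim(1+|t-s|)^{-\frac{d-1}2}$, then $\|U(t)f\|_{L^qL^r}\lesssim\|f\|_{L^2}$ for the exponents \eqref{adm}. Choose a real $\chi\in C_0^\infty(0,\infty)$ with $\sum_{j\in\mathbb Z}\chi(2^{-j}\lambda)^2=1$ for $\lambda>0$, and let $P_j=\chi(2^{-j}\sq)$. Theorem \ref{thmdisp} and scaling give
\begin{equation}\label{Strj}
\|e^{\pm it\sq}P_jf\|_{L^q(\R;L^r(\Omega))}\lesssim2^{j\beta}\|P_jf\|_{L^2(\Omega)} .
\end{equation}

The second is the spectral multiplier theorem of \cite{DOS}, which applies on any open subset of $\R^d$ because the Dirichlet heat kernel is bounded by the free one. It gives $\|m(\sq)\|_{L^r\to L^r}\lesssim\sup_{n\leq d,\,\lambda>0}|\lambda^nm^{(n)}(\lambda)|$ for $1<r<\infty$. By Khinchin's inequality and duality,
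\[
\|g\|_{L^r(\Omega)}\lesssim\Big\|\Big(\sum_j|P_jg|^2\Big)^{1/2}\Big\|_{L^r(\Omega)} .
\]
Since $q,r\geq2$, Minkowski's inequality lets us sum \eqref{Strj} in $\ell^2$. This proves Theorem \ref{thmStri}.\qed

\section{Failure of dispersion for the Schr\"odinger flow}\label{secSch}

Write $x=(x',x_3)$, and let $\nabla'$ and $\Delta'$ act on $x'\in\R^2$. Let $\mathcal G$ be the set of smooth, convex, radial functions on $\R^2$ that vanish near the origin and are affine in $|x'|$ for large $|x'|$. Such functions are nonnegative. For $g\in\mathcal G$ put
\[
S_g=e^{i\Delta'}e^{2ig}e^{i\Delta'} .
\]
This operator describes the reflection of a fast wave packet on a nearly flat mirror of profile $g$. By Lemma \ref{lemzone}, the norms $\|S_g\|_{L^1\to L^\infty}$ are unbounded. Choose a sequence $(g_j)_{j\geq1}$ in $\mathcal G$ along which these norms are unbounded, and in which every term occurs infinitely often.

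\subsection{The obstacle}
Let
\[
G=\sum_{j\geq1}T_j,\qquad T_j(x')=\frac{\varepsilon_j}{v_j}\,g_j\Big(\frac{x'}{\varepsilon_j}\Big),
\]
with parameters chosen inductively. First take $\varepsilon_j\leq1/j$ so small that $T_1,\dots,T_{j-1}$ vanish for $|x'|\leq j\varepsilon_j$. Then take $v_j\geq j$ so large that the norm of $T_j$ in $C^{j+1}(|x'|\leq2)$ is at most $2^{-j}$, and at most $2^{-j}\varepsilon_i/v_i$ for every $i<j$.

On $|x'|\leq2$, the function $G$ is smooth and convex, and $0\leq G\leq1$. The rescaled functions $G_j(x')=v_j\varepsilon_j^{-1}G(\varepsilon_jx')$ satisfy
\begin{equation}\label{Gj}
\|G_j-g_j\|_{C^2(|x'|\leq j)}\leq2^{-j}.
\end{equation}
Let $\vartheta$ be smooth, convex and nondecreasing, with $\vartheta=0$ on $[0,3/2]$ and $\vartheta(2)>2$. Define
\[
\Theta=\{|x|\leq2:\ x_3+G(x')+\vartheta(|x|)\leq0\}.
\]
The defining function is convex, positive on $|x|=2$, and negative at $(0,0,-1)$. Hence $\Theta$ is compact and convex, with smooth boundary. Over $|x'|<1$ its upper boundary is the graph $x_3=-G(x')$.

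\subsection{The reflected wave packet}
Suppose that $\|e^{it\Delta_D}\|_{L^1\to L^\infty}\leq C_0t^{-3/2}$ for all small $t>0$. Let $\Delta_j$ be the Dirichlet Laplacian of $\Omega_j=\varepsilon_j^{-1}\Omega$. By scaling,
\begin{equation}\label{hypS}
\|e^{2i\Delta_j}\|_{L^1(\Omega_j)\to L^\infty(\Omega_j)}\leq C_0\qquad\text{for large }j.
\end{equation}
Fix a term $g$ of the sequence, and let $j\to\infty$ through the indices with $g_j=g$. Write $v=v_j$ and $s=x_3+G_j(x')/v$. For $|x'|<j$, the region above the obstacle is $\{s>0\}$. The coordinates $(x',s)$ preserve volume, and in them
\[
\Delta=\partial_s^2+(\nabla'+v^{-1}\nabla G_j\,\partial_s)^2 .
\]

Let $\gamma(t,\cdot)=e^{it\partial_s^2}e^{-s^2}$. The functions
\[
\varphi_\pm(t,s)=e^{\mp ivs-iv^2t}\gamma(t,s\pm2vt)
\]
solve $(i\partial_t+\partial_s^2)\varphi_\pm=0$ and agree at $s=0$. Given $f\in C_0^\infty(\R^2)$, set
\[
w(t)=e^{ig}e^{i(t+1)\Delta'}f\quad(t\leq0),\qquad w(t)=e^{-ig}e^{it\Delta'}e^{2ig}e^{i\Delta'}f\quad(t\geq0).
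\]
This function is continuous and piecewise smooth in $t$, with values in the Schwartz space. With $\mathcal P_\pm=i\partial_t+(\nabla'\mp i\nabla g)^2$, it satisfies $\mathcal P_+w=0$ for $t<0$ and $\mathcal P_-w=0$ for $t>0$.

Let $\eta_R=\eta(x'/R)$, where $R\geq1$, $\eta\in C_0^\infty(\R^2)$, $0\leq\eta\leq1$ and $\eta=1$ near $0$. For fixed $R$ and large $j$ define
\[
u_j=(\varphi_+-\varphi_-)\,\eta_Rw\quad\text{for }s>0,
\]
and $u_j=0$ in the rest of $\Omega_j$. Then $u_j(t)\in H^2\cap H^1_0(\Omega_j)$. For $n=1,2$ we have $(v^{-1}\partial_s)^n\varphi_\pm=(\mp i)^n\varphi_\pm+O(1/v)$ in $L^2(ds)$. Together with \eqref{Gj}, this gives
\[
(i\partial_t+\Delta)u_j=\varphi_+\mathcal P_+(\eta_Rw)-\varphi_-\mathcal P_-(\eta_Rw)+o(1)
\]
in $L^2(s>0)$ as $j\to\infty$, uniformly for $0<|t|\leq1$.

For fixed $t<0$, the norm of $\varphi_-$ in $L^2(s>0)$ tends to zero, and $\mathcal P_+(\eta_Rw)=O(1/R)$ in $L^2(\R^2)$. For $t>0$ the same holds with the signs exchanged. Dominated convergence and Duhamel's formula yield
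\begin{equation}\label{Duh}
\limsup_j\|u_j(1)-e^{2i\Delta_j}u_j(-1)\|_{L^2(\Omega_j)}\leq C_{f,g}/R .
\end{equation}

Let $f_1\in C_0^\infty(\R^2)$, and take $R$ so large that $\eta_R=1$ on its support. Test against $\psi_j=1_{s>0}\,\varphi_-(1,s)e^{-ig}f_1$, which is bounded in $L^2$. We have
\[
\langle u_j(1),\psi_j\rangle\to-\|\gamma(0)\|_{L^2}^2\langle S_gf,f_1\rangle .
\]
Also $\|u_j(-1)\|_{L^1}\leq C\|f\|_{L^1}$ and $\|\psi_j\|_{L^1}\leq C\|f_1\|_{L^1}$, with an absolute constant $C$. Use \eqref{hypS} and \eqref{Duh}, and then let $R\to\infty$. We obtain $\|S_g\|_{L^1\to L^\infty}\leq C'C_0$ with $C'$ absolute. This holds for every term $g$ of the sequence, a contradiction. Theorem \ref{thmSch} is proved.\qed

\section{Appendix}

The profile below is a convex version of a Fresnel zone plate. It has $N$ circular edges, whose contributions reach the axis in phase.

\begin{lemma}\label{lemzone}
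We have $\sup_{g\in\mathcal G}\|S_g\|_{L^1(\R^2)\to L^\infty(\R^2)}=\infty$.
\end{lemma}

\begin{proof}
Suppose that the supremum $A$ is finite. Test $S_g$ on both sides with the Gaussian $(4\pi\varepsilon)^{-1}e^{-|x'|^2/4\varepsilon}$. With $a=(1-i\varepsilon)^{-1}$, this gives
\begin{equation}\label{Ia}
\frac{|a|^2}{8\pi}|I_a|\leq A,\qquad I_a=\int_0^\infty e^{i\Phi_a(r)}r\,dr,\qquad \Phi_a(r)=\frac{ar^2}2+2g(r).
\end{equation}
Since $\operatorname{Im}a>0$, the integral converges absolutely. By mollifying in $r$, we see that \eqref{Ia} also holds for the following piecewise linear convex profile.

Let $0=r_0<r_1<\dots<r_N<r_{N+1}=\infty$, let $g(0)=0$, and let $2g'=r_n$ on $(r_n,r_{n+1})$. Choose $r_1,\dots,r_N$ successively so that
\[
r_n\geq\max(1,3r_{n-1}),\qquad \Phi_1(r_n)\in2\pi\mathbb Z .
\]
This is possible because, once $r_1,\dots,r_{n-1}$ are fixed, $\Phi_1(r_n)$ is a continuous unbounded function of $r_n$.

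Put $\theta_a=r/\Phi_a'$. An integration by parts gives
\[
I_a=i\Big(\frac1a+\int_{(0,\infty)}e^{i\Phi_a}\,d\theta_a\Big).
\]
The measure $d\theta_a$ has atoms at $r_1,\dots,r_N$, and density $r_n(ar+r_n)^{-2}$ on $(r_n,r_{n+1})$. We may therefore let $\varepsilon\to0$ by dominated convergence. For $a=1$, the atom at $r_n$ has mass
\[
\frac12-\frac{r_n}{r_n+r_{n-1}}\leq-\frac14,
\]
and $e^{i\Phi_1(r_n)}=1$. The density vanishes on $(0,r_1)$. For $n\geq1$, another integration by parts gives
\[
\Big|\int_{r_n}^{r_{n+1}}\frac{r_n\,e^{i\Phi_1}}{(r+r_n)^2}\,dr\Big|=\Big|\int_{r_n}^{r_{n+1}}\frac{r_n}{(r+r_n)^3}\,d\big(e^{i\Phi_1}\big)\Big|\leq\frac1{4r_n^2},
\]
and these terms sum to less than $1$. Hence $8\pi A\geq N/4-2$ for every $N$, which is impossible.
\end{proof}

\end{document}
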